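# Hilbert's fourth problem for asymmetric metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct all continuous, not necessarily symmetric, metrics on convex open subsets of $\mathbb R^n$ for which segments are shortest paths. On relatively compact subdomains, each is given, up to an exact term, by a one-dimensional integral of a single function on the sphere $S^n$. Globally, each is given by Busemann's Crofton formula with one additional logarithmic term. We also prove that every irreversible path geometry on a surface is locally the geodesic system of a Finsler metric, answering a question of Álvarez Paiva and Berck.

## 1. Introduction

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be open and convex. A *projective metric* is a continuous function $d:\Omega\times\Omega\to[0,\infty)$ such that
$$d(x,z)\le d(x,y)+d(y,z),\qquad\text{with equality when }y\in[x,z].$$
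Symmetry is not assumed. Strict positivity off the diagonal plays no role below, and can be added to both sides of each characterization. Hilbert's fourth problem, in Busemann's formulation [Bu, AG], asks for the construction of all such metrics.

### 1.1 Previous results

Hamel [Ha] reduced the smooth problem to a linear system of differential equations. The **symmetric** problem was solved by Busemann, Pogorelov and Szabó [Bu, Po, Sz]; see also [Am, Al] for the plane. In that solution, $d(x,y)$ is the mass of the hyperplanes separating $x$ from $y$, for a measure or distribution satisfying a positivity condition.

The **asymmetric** problem includes asymmetric norms and Funk metrics, which this construction does not produce. The following cases were known.

- On all of $\mathbb RP^n$, a projective Finsler metric is a reversible one plus an exact form. This is due to Berck for $n=2$ and to Álvarez Paiva in general [AP].
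- A periodic $C^2$ projective Finsler metric on $\mathbb R^n$ is a norm plus an exact form [AG].
- Metrics of constant flag curvature have been classified; see [LZ, LLZ] and their references.
- Recently Shen [Sh] found the local Taylor expansions of all solutions of Hamel's equations that are real analytic in the base point.

Álvarez Paiva and Barbosa Gomes [AG, §§1–2] record the general problem as unsolved, even for $\Omega=\mathbb R^n$.

### 1.2 New results

Throughout, $U$ and $W$ denote nonempty bounded convex open sets. Write $[\varphi](x,y)=\varphi(y)-\varphi(x)$. A *Lagrangian* is a real function $F(x,v)$, smooth for $v\ne0$ and positively homogeneous of degree one in $v$. Put
$$d_F(x,y)=\int_0^1F(x+t(y-x),y-x)\,dt.$$
Call $F$ a *Hamel Lagrangian* if $F_{x^iv^j}=F_{x^jv^i}$ for all $i,j$. Call it a *Finsler metric* if, for $v\neq0$, we have $F>0$ and $D_v^2F$ is positive definite on $v^\perp$.

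Write points of $\mathbb R^{n+1}$ as $Z=(s,w)$, and set $X=(1,x)$, $Y=(1,y)$, $V=(0,v)$. Regard a real function $h$ on $S^n$ as a function on $\mathbb R^{n+1}\setminus\{0\}$ that is positively homogeneous of degree zero. Put $h_\pm(x)=h(\pm X)$. We say that $h$ is *even over $U$* if $h_+=h_-$ on $U$. For such $h$ and $x,y\in U$, define
$$d_h(x,y)=\int_0^\infty\big[h(Y-\lambda X)-h(Y+\lambda X)\big]\frac{d\lambda}{\lambda},\tag{1}$$
$$G_h(x,v)=\int_{\mathbb R}D_w^2h(V+sX)\,ds\qquad(v\neq0).\tag{2}$$
If $h$ is smooth, also define
$$F_h(x,v)=\int_0^\infty\big[h_+(x+rv)+h_-(x-rv)-2h_+(x)\big]\frac{dr}{r^2}.\tag{3}$$

Fix $0<\sigma<1/2$. Let $\mathcal H_U$ be the closed subspace of the Sobolev space $H^\sigma(S^n)$ consisting of the functions even over $U$. For $h\in\mathcal H_U$, Lemma 5 shows that (1) converges absolutely almost everywhere and that (2) defines a matrix-valued distribution.

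**Theorem 1 (potential formula).**

(a) *A continuous function $d\ge0$ on $\Omega\times\Omega$ is a projective metric if and only if, for every $U\Subset\Omega$, there are $h\in\mathcal H_U$ and $\varphi\in C(U)$ such that $G_h\ge0$ on $U\times(\mathbb R^n\setminus\{0\})$ and*
$$d=d_h+[\varphi]\quad\text{almost everywhere on }U\times U.\tag{4}$$
*If $d$ is symmetric, one can take $h$ even on all of $S^n$ and $\varphi=0$.*

(b) *If $h$ is smooth and even over $U$, then $F_h$ is a Hamel Lagrangian on $U$. Conversely, every Hamel Lagrangian on $\Omega$ equals $F_h+\nabla\varphi\cdot v$ on each $U\Subset\Omega$, with $h$ of this kind and $\varphi$ smooth.*

(c) *For a projective metric $d$, equation (4) has a unique solution of least norm in $\mathcal H_U\times L^2(U)$. For any orthonormal basis $(e_i)$ of $L^2(U\times U)$, it is the norm limit, as $j\to\infty$, of the least-norm solutions of $\langle d_h+[\varphi]-d,e_i\rangle=0$, $i\le j$.*

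Thus, apart from the exact term, all the asymmetry comes from the odd part of $h$, which lives outside the domain. For example, take $h_+=\mathbf 1_{\mathbb R^n\setminus\Omega}$ and $h_-=0$. Then (1) is the Funk metric $\log(|x-z|/|y-z|)$, where $z$ is the point at which the ray from $x$ through $y$ leaves $\Omega$.

For smooth data, the sign condition can be met by an explicit choice of one constant.

**Corollary.** *Let $h$ be any smooth function even over a convex neighbourhood of $\overline U$, and let $\varphi$ be smooth near $\overline U$. Let $c_0$ be the maximum of $-F_h(x,v)-\nabla\varphi(x)\cdot v$ and $-w^TG_h(x,v)w$ over $x\in\overline U$ and orthonormal $v,w$. For $c>c_0$,*
$$d_h+[\varphi]+c|x-y|$$
*is the distance of a projective Finsler metric on $U$. If $U\Subset\Omega$, every projective Finsler metric on $\Omega$ has this form on $U$, and every projective metric on $\Omega$ is a uniform limit of such metrics on $U\times U$.*

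The second formula is global and has unique data. Let
$$\Pi=\{(\xi,p)\in S^{n-1}\times\mathbb R:\ p=\xi\cdot x\text{ for some }x\in\Omega\}$$
be the space of cooriented hyperplanes meeting $\Omega$. Parity refers to $(\xi,p)\mapsto(-\xi,-p)$. An odd $b$ on $\Pi$ is *balanced* if $\int\xi\,b(\xi,\xi\cdot x)\,d\xi=0$ on $\Omega$. For real $a$ and $b$, with $a$ even and $b$ odd, put
$$d_{a,b}(x,y)=\iint_{\xi\cdot x<p<\xi\cdot y}\Big[a(\xi,p)+b(\xi,p)\log\big(\xi\cdot(y-x)\big)\Big]dp\,d\xi,\tag{5}$$
$$Q_{a,b}(x,v)=\int_{S^{n-1}}\xi\xi^T\Big[a(\xi,\xi\cdot x)\,\delta(\xi\cdot v)+\tfrac12\,b(\xi,\xi\cdot x)\,\mathrm{p.v.}\frac1{\xi\cdot v}\Big]d\xi.\tag{6}$$
These expressions extend continuously to distributions $a,b$ (Section 5).

**Theorem 2 (logarithmic Crofton formula).**

(a) *A continuous function $d\ge0$ on $\Omega\times\Omega$ is a projective metric if and only if*
$$d=d_{a,b}+[\varphi]$$
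*for distributions $a,b\in\mathcal D'(\Pi)$ and $\varphi\in\mathcal D'(\Omega)$ with $a$ even, $b$ odd and balanced, and $Q_{a,b}\ge0$ for $v\ne0$. The pair $(a,b)$ is uniquely determined by $d$.*

(b) *Smooth pairs $(a,b)$, with $a$ even and $b$ odd and balanced, correspond bijectively to Hamel Lagrangians on $\Omega$ modulo exact forms.*

(c) *An odd distribution, respectively smooth function, $b$ is balanced if and only if it is a limit in $\mathcal D'(\Pi)$, respectively $C^\infty(\Pi)$, of linear combinations of*
$$\mathcal Y_k(\xi)\,p^j,\qquad j\ge0,\quad k\in\{j+3,j+5,\dots\},$$
*where $\mathcal Y_k$ is a spherical harmonic of degree $k$.*

For $b=0$, formula (5) is Busemann's. Theorems 1 and 2 solve the asymmetric problem in the sense in which Pogorelov and Szabó solved the symmetric one. As in their work, the triangle inequality becomes a sign condition on the data, and for nonsmooth data the continuity of $d$ is a separate requirement.

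Finally, we replace straight lines by arbitrary curves. A *path geometry* on a surface is locally the family of oriented curves solving
$$\dot x=(\cos\alpha,\sin\alpha),\qquad\dot\alpha=\kappa(x,\alpha),$$
where $\kappa$ is smooth and $2\pi$-periodic in $\alpha$. Reversing a path need not give a path.

**Theorem 3.** *Near any point, the paths of a path geometry on a surface are exactly the oriented geodesics of a Finsler metric, smooth and strongly convex in all directions.*

Constructions going back to Sonin and Darboux give Lagrangians defined only in a cone of directions. Álvarez Paiva and Berck proved the reversible case and posed the general case as [AB, Question 2]. Tabachnikov [Ta] treated circles of fixed radius. Kruglikov and Matveev [KM, §1.2] list the general case as open.

### 1.3 Method and credit

The least-norm selection in Theorem 1(c) comes from Offen's work on learning Lagrangians [Of]. He treats prescribed motions as linear constraints on a highly non-unique Lagrangian and normalizes the gauge. He then selects a least-norm solution in a Hilbert space, and obtains convergence from a uniform norm bound. His theorem assumes that a true Lagrangian belongs to the chosen space. Our main task is to find a Hilbert space in which *every* projective metric is represented, and to prove the norm bound (Proposition 6).

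Smoothing projective metrics is due to Pogorelov, and plane-wave analysis of Hamel's equations is classical in the symmetric case [Po, Sz, GS]. John [Jo] showed that line integrals solve equations of this form. Section 6 uses Beylkin's parametrix for generalized Radon transforms [Be]. Standard facts on homogeneous distributions and pseudodifferential operators are in [Hö]. Our Fourier convention is $\hat u(\zeta)=\int u(Z)e^{-i\zeta\cdot Z}dZ$.

## 2. Hamel Lagrangians and an a priori bound

**Lemma 1 (classical).** *On a convex domain, $d_F$ satisfies the triangle inequality if and only if $F$ is a Hamel Lagrangian convex in $v$.*

*Proof.* Assume the triangle inequality. Apply it to $x$, $x+tv$, $x+t(v+w)$, divide by $t$ and let $t\downarrow0$. This gives convexity. Segments minimize $F$-length among polygons, hence among smooth curves. The Euler–Lagrange equations therefore give $\sum_jv^jF_{x^jv^i}=F_{x^i}$. Differentiating in $v^k$ yields
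$$\sum_jv^jF_{x^jv^iv^k}=F_{x^iv^k}-F_{x^kv^i}.$$
The left side is symmetric in $i,k$ and the right side is antisymmetric, so both vanish.

Conversely, let $e=z-x\ne0$. Hamel's equations give a function $u$ with $\nabla u=F_v(\cdot,e)$. By convexity and homogeneity, $\nabla u\cdot v\le F(\cdot,v)$, with equality at $v=e$. Thus $d_F(x,z)=u(z)-u(x)\le d_F(x,y)+d_F(y,z)$. ∎

A matrix $\gamma\in GL(n+1)$ near the identity acts projectively on a given bounded set, by $\gamma X\in\mathbb R_+(1,\gamma x)$. This action preserves segments. Let $\rho$ be a smooth probability density for Haar measure, supported near the identity. We write $\rho\to I$ when its support shrinks to the identity. Put
$$d_\rho(x,y)=\int d(\gamma x,\gamma y)\rho(\gamma)\,d\gamma.$$

**Lemma 2.** *Let $d$ be a projective metric on $\Omega$ and let $W\Subset\Omega$. Then $d_\rho\to d$ uniformly on $W\times W$ as $\rho\to I$. On $W$ we have $d_\rho=d_F$, where $F\ge0$ is a Hamel Lagrangian convex in $v$.*

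*Proof.* Uniform convergence is clear, and $d_\rho$ is a projective metric.

Near a pair $x_0\ne y_0$, choose matrices $\gamma_{x,y}$ near $I$, depending smoothly on $(x,y)$ and taking $(x_0,y_0)$ to $(x,y)$. Then
$$d_\rho(x,y)=\int d(\gamma x_0,\gamma y_0)\rho(\gamma\gamma_{x,y}^{-1})\,d\gamma,$$
so $d_\rho$ is smooth off the diagonal. By additivity on segments, for small $\varepsilon>0$,
$$F(x,v):=\lim_{t\downarrow0}\frac{d_\rho(x,x+tv)}t=\partial_t\big|_{t=0}\,d_\rho(x-\varepsilon v,x+tv).$$
Hence $F$ is a nonnegative Lagrangian, and integration along segments gives $d_\rho=d_F$. Now apply Lemma 1. ∎

Let $\Gamma(W)$ be the open cone $\{(-\xi\cdot x,\xi):x\in W,\ \xi\ne0\}\subset\mathbb R^{n+1}$. We write its points as $\zeta=(\tau,\xi)$.

**Lemma 3.** *Let $F$ be a Hamel Lagrangian on $W$.*

(a) *There is a smooth function $m$ on $\Gamma(W)$, homogeneous of degree $-n-1$ and satisfying $m(-\zeta)=\overline{m(\zeta)}$, such that the Fourier transform of $D_v^2F(x,\cdot)$ is the locally integrable function*
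$$-\xi\xi^T\,m(-\xi\cdot x,\xi).\tag{7}$$
*This part also holds on unbounded convex domains.*

(b) *Suppose that $F\ge0$ is convex in $v$ and that $d_F\le D$ on $W\times W$. Let $\theta\in C_c^\infty(\Gamma(W))$ and define $u$ by $\hat u=\theta m$. Then*
$$|u|+|\nabla u|\le CD,\qquad\int_{|Z|<R}(|u|+|\nabla u|)\,dZ\le CDR^n\quad(R\ge1),\tag{8}$$
*where $C$ depends only on $W$ and $\theta$.*

*Proof.* (a) The Fourier transform $\hat F(x,\xi)$ in $v$ is smooth for $\xi\ne0$ and homogeneous of degree $-n-1$. The functions $F_{x^i}(x,\cdot)$ are Lipschitz, so Hamel's equations hold distributionally across $v=0$. Therefore
$$\xi_j\partial_{x^i}\hat F=\xi_i\partial_{x^j}\hat F.$$
It follows that $\hat F(\cdot,\xi)$ is constant on each convex set $W\cap\{\xi\cdot x=p\}$. Thus $\hat F(x,\xi)=m(-\xi\cdot x,\xi)$, with $m$ as stated.

Since $n\ge2$ and $F_v(x,\cdot)$ is bounded, the distributional Hessian of $F(x,\cdot)$ is its pointwise Hessian. Its Fourier transform agrees with (7) off the origin. The difference is supported at the origin and homogeneous of degree $1-n>-n$, so it vanishes.

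(b) Choose $0\le\chi\in C_c^\infty(W)$ such that each hyperplane $\tau+\xi\cdot x=0$ with $(\tau,\xi)\in\operatorname{supp}\theta$ meets $\{\chi>0\}$. Define
$$B(s,w)=\int\chi(x)F(x,w-sx)\,dx.$$
This function is nonnegative, convex and homogeneous of degree one on $\mathbb R^{n+1}$.

Let $e_i$ be the coordinate vectors. We have $F(x,v)\le|v|\sum_{i,\pm}F(x,\pm e_i)$. Integrating first along lines parallel to $e_i$ gives $\int\chi F(x,\pm e_i)\,dx\le CD$. Hence $B(Z)\le CD|Z|$, and by subadditivity $B$ is $CD$-Lipschitz. The Laplacian $\Delta B$ is a positive measure. Testing it against a cutoff and integrating by parts once gives
$$\Delta B(\text{any ball of radius }R)\le CDR^n.\tag{9}$$

On $\{\xi\ne0\}$, the Fourier transform of $(s,w)\mapsto F(x,w-sx)$ is $2\pi\delta(\tau+\xi\cdot x)\hat F(x,\xi)$. Consequently $\hat B=rm$ on $\Gamma(W)$, where
$$r(\tau,\xi)=2\pi\int\chi(x)\,\delta(\tau+\xi\cdot x)\,dx$$
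is smooth and is positive on $\operatorname{supp}\theta$. Thus $u=k*\Delta B$, where $\hat k=-\theta/(r|\zeta|^2)$. The Schwartz function $k$ does not depend on $F$.

Summing (9) over unit cubes proves the first bound in (8). Fubini's theorem and (9) bound the integral in (8) by $(\|k\|_1+\|\nabla k\|_1)\,CDR^n$. ∎

## 3. Potentials

**Lemma 4.** *Let $h$ be smooth on $S^n$.*

(a) *Without any parity assumption, (2) converges and $G_h(x,v)v=\nabla h_-(x)-\nabla h_+(x)$.*

(b) *If $h$ is even over $U$, then $F_h$ is a Hamel Lagrangian on $U$, with $D_v^2F_h=G_h$ and $d_{F_h}=d_h$.*

*Proof.* (a) Convergence follows from $|D^2h(Z)|\le C|Z|^{-2}$. The function $q=\partial_{w^i}h$ is homogeneous of degree $-1$. Euler's identity gives
$$Dq(V+sX)V=-\frac d{ds}\big[s\,q(V+sX)\big].$$
Its integral over $\mathbb R$ is $-q(X)-q(-X)=-\partial_ih_+(x)+\partial_ih_-(x)$.

(b) Substituting $s=1/r$ in (3) gives
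$$F_h(x,v)=\int_0^\infty\big[h(V+sX)+h(V-sX)-2h_+(x)\big]ds.$$
Because $h_+=h_-$ near $x$, the integrand and all its $(x,v)$-derivatives are $O(s^{-2})$, locally uniformly. So $F_h$ is a Lagrangian with Hessian $G_h$. The derivative $\partial_{x^i}\partial_{v^j}$ of the integrand is
$$s\big[h_{w^iw^j}(V+sX)-h_{w^iw^j}(V-sX)\big],$$
which is symmetric in $i,j$.

Let $v=y-x\ne0$ and $k(c)=h(V+X/c)$. This equals $h_+(x+cv)$ for $c>0$ and $h_-(x+cv)$ for $c<0$. It extends smoothly across $c=0$, and $k'(c)=O(c^{-2})$ at infinity. Since $[x,y]\subset U$, for $0\le t\le1$ we have
$$F_h(x+tv,v)=\int_0^\infty\frac{k(t+r)+k(t-r)-2k(t)}{r^2}\,dr=\mathrm{p.v.}\!\int_{\mathbb R}\frac{k'(c)}{c-t}\,dc.$$
Therefore
$$d_{F_h}(x,y)=\int_{\mathbb R}k'(c)\log\Big|\frac c{c-1}\Big|\,dc.\tag{10}$$

On the other hand, $h(Y\mp\lambda X)=k(1/(1\mp\lambda))$. Integrate (1) by parts against $\log\lambda$. The boundary terms vanish, since the bracket is $O(\min(\lambda,1/\lambda))$. Now substitute $c=1/(1\mp\lambda)$, so that $\lambda=|(c-1)/c|$. The two terms give the parts of (10) over $\mathbb R\setminus[0,1]$ and over $[0,1]$, respectively. ∎

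**Lemma 5.** *For $h\in\mathcal H_U$, the integral (1) converges absolutely almost everywhere, and*
$$\|d_h\|_{L^2(U\times U)}\le C\|h\|_{H^\sigma}.$$
*The map $h\mapsto G_h$ extends continuously from $L^2(S^n)$ to distributions on $U\times(\mathbb R^n\setminus\{0\})$.*

*Proof.* For fixed $x$, the maps $(\lambda,y)\mapsto Y\mp\lambda X$ are injective with Jacobian $\pm1$. So the range $1/2\le\lambda\le2$ contributes at most $C\|h\|_{L^2}$.

For $\lambda\le1/2$ and $f=h_+$ or $f=h_-$, we have, uniformly in $x\in U$,
$$\Big\|f\Big(\frac{y\mp\lambda x}{1\mp\lambda}\Big)-f(y)\Big\|_{L^2(U,dy)}\le C\lambda^\sigma\|h\|_{H^\sigma}.\tag{11}$$
For exponent $0$ this is a change of variables. For exponent $1$ it follows by differentiating in $\lambda$. Interpolation gives (11). By Minkowski's inequality, it controls the range $\lambda\le1/2$.

For $\lambda\ge2$, put $t=1/\lambda$. The bracket in (1) is
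$$h_-\Big(\frac{x-ty}{1-t}\Big)-h_+\Big(\frac{x+ty}{1+t}\Big).$$
Use $h_-(x)=h_+(x)$ and (11) with $x$ and $y$ exchanged.

Finally, for a test function $\eta(x,v)$ put $\tilde\eta(s,w)=\int\eta(x,w-sx)\,dx$. For smooth $h$,
$$\langle G_h,\eta\rangle=\int h\,D_w^2\tilde\eta\,dZ.$$
The function $\tilde\eta$ is supported in $|w|\le C(1+|s|)$. For $s\ne0$ it equals $|s|^{-n}\int\eta((w-v)/s,v)\,dv$. Thus $|D_w^2\tilde\eta|\le C(1+|Z|)^{-n-2}$, and the pairing is continuous on $L^2(S^n)$. ∎

**Proposition 6.** *Let $U\Subset W$ and let $F$ be a Hamel Lagrangian on $W$. Then $F=F_h+\nabla\varphi\cdot v$ on $U$, with $h$ smooth and even over $U$ and $\varphi$ smooth. If $F\ge0$ is convex in $v$ and $d_F\le D$ on $W\times W$, we can arrange*
$$\|h\|_{H^\sigma(S^n)}\le C(U,W,\sigma)\,D.$$

*Proof.* **Step 1: construction.** Fix the following real functions, independently of $F$.

- Let $0\le\omega\in C_c^\infty(0,\infty)$ satisfy $\int\omega(t)\,dt/t=1$.
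- Let $\psi$ be smooth, even and homogeneous of degree zero on $\mathbb R^{n+1}\setminus\{0\}$, equal to $1$ on $\Gamma(U)$ and supported in $\Gamma(W)$.
- Let $\mu_0$ be smooth, even and homogeneous of degree $-n-1$, vanishing on $\Gamma(U)$. Normalize it so that the function $u_0$ with $\hat u_0=\omega(|\zeta|)\mu_0$ has $u_0(0)=1$. This is possible because $(\pm1,0)\notin\overline{\Gamma(U)}$.

With $m$ as in Lemma 3, define $\hat u_1=\omega(|\zeta|)\psi m$ and $u=u_1-u_1(0)u_0$. Then $u$ is a real Schwartz function, $u(0)=0$, and $\hat u=\omega(|\zeta|)m$ on $\Gamma(U)$. Hence
$$h_1(Z)=\int_0^\infty u(tZ)\,\frac{dt}t\tag{12}$$
is smooth off the origin and homogeneous of degree zero.

**Step 2: the Hessians agree.** Fix $x\in U$ and put $u_x(v)=\int u(V+sX)\,ds$. This is a Schwartz function. Its Fourier transform at $\xi$ is $\hat u(\zeta)$, where $\zeta=(-\xi\cdot x,\xi)$. By Fubini's theorem,
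$$G_{h_1}(x,v)=\int_0^\infty(D^2u_x)(tv)\,dt.$$
The integral of the absolute value is at most $C/|v|$, so we may take Fourier transforms under the integral. The result is
$$-\xi\xi^Tm(\zeta)\int_0^\infty\omega(|\zeta|/t)\,\frac{dt}t=-\xi\xi^Tm(\zeta).$$
By (7), $G_{h_1}=D_v^2F$ over $U$.

**Step 3: evenness over $U$.** Homogeneity gives $(D_v^2F)v=0$. By Lemma 4(a), $(h_1)_+-(h_1)_-$ is therefore a constant $2c$ on $U$.

To remove it, take a smooth probability density $\varrho$ on $\mathbb R^{n+1}$, supported so close to $(1,0)$ that $\zeta\cdot X\ge1/2$ for $\zeta\in\operatorname{supp}\varrho$ and $x\in U$. Put
$$h_0(Z)=\int\operatorname{sgn}(\zeta\cdot Z)\varrho(\zeta)\,d\zeta.$$
This is homogeneous of degree zero. It is smooth, as one sees by rotating $Z$ to a fixed direction. On $U$ we have $(h_0)_\pm=\pm1$. Moreover,
$$\int_{\mathbb R}\big[h_0(V+sX)-\operatorname{sgn}s\big]ds=2\int\frac{\zeta\cdot V}{\zeta\cdot X}\varrho(\zeta)\,d\zeta$$
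is linear in $v$, so $G_{h_0}=0$ over $U$.

Thus $h=h_1-ch_0$ is even over $U$, and $D_v^2(F-F_h)=0$ by Lemma 4(b). Since $\mathbb R^n\setminus\{0\}$ is connected, $F-F_h$ is a one-form. It is closed by Hamel's equations, hence exact on $U$.

**Step 4: the estimate.** Under the additional hypotheses, $u_1$ satisfies (8), and therefore so does $u$. Multiplying the two bounds gives
$$\int_{|Z|<t}(u^2+|\nabla u|^2)\,dZ\le CD^2t^n\qquad(t\ge1).$$
On the unit ball $\mathbb B\subset\mathbb R^{n+1}$ this implies, for $t\ge1$,
$$\|u(t\,\cdot)\|_{L^2(\mathbb B)}\le CDt^{-1/2},\qquad\|u(t\,\cdot)\|_{H^1(\mathbb B)}\le CDt^{1/2}.$$
By interpolation, $\|u(t\,\cdot)\|_{H^\sigma(\mathbb B)}\le CDt^{\sigma-1/2}$. For $t\le1$ this norm is at most $CDt$, because $u(0)=0$. Since $\sigma<1/2$, formula (12) gives $\|h_1\|_{H^\sigma(\mathbb B)}\le CD$.

Radial averaging over $1/2<|Z|<1$ is bounded from $H^\sigma(\mathbb B)$ to $H^\sigma(S^n)$, again by interpolation. Hence $\|h_1\|_{H^\sigma(S^n)}\le CD$. Finally, $|c|\le C\|h_1\|_{L^2}$, and $h_0$ is fixed. ∎

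## 4. Proof of Theorem 1

Part (b) follows from Lemma 4 and Proposition 6. For the rest we use an abstract form of the convergence argument in [Of].

**Lemma 7.** *Let $T:E\to L$ be a bounded linear map between Hilbert spaces, and let $(e_i)$ be an orthonormal basis of $L$. Suppose that $Tz_k\to d$ for a bounded sequence $(z_k)$. Then $Tz=d$ has a unique least-norm solution $z^*$. The least-norm solutions $z^{(j)}$ of $\langle Tz-d,e_i\rangle=0$, $i\le j$, converge to $z^*$ in norm.*

*Proof.* A weak limit point of $(z_k)$ solves $Tz=d$, so the projection theorem gives $z^*$. The finite systems define nested closed affine subspaces with intersection $T^{-1}(d)$. For $k\ge j$, orthogonality gives
$$\|z^{(k)}-z^{(j)}\|^2=\|z^{(k)}\|^2-\|z^{(j)}\|^2.$$
Since $\|z^{(j)}\|\le\|z^*\|$, the sequence is Cauchy. Its limit solves $Tz=d$ and has norm at most $\|z^*\|$, so it equals $z^*$. ∎

**Existence of the representation.** Let $d$ be a projective metric and choose $U\Subset W\Subset\Omega$. By Lemma 2, Proposition 6 and Lemma 4, for a sequence $\rho_k\to I$ we have
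$$d_{\rho_k}=d_{h_k}+[\varphi_k]\quad\text{on }U\times U,$$
with $h_k$ bounded in $\mathcal H_U$. By Lemma 5, $[\varphi_k]$ is bounded in $L^2(U\times U)$. Normalize $\int_U\varphi_k=0$. Then $\|[\varphi_k]\|_2^2=2|U|\,\|\varphi_k\|_2^2$, so $\varphi_k$ is bounded in $L^2(U)$. Lemma 7, applied to $T(h,\varphi)=d_h+[\varphi]$, proves (c) and gives (4) with $\varphi\in L^2(U)$.

**Parity.** The substitution $\lambda\mapsto1/\lambda$ shows that exchanging $x$ and $y$ in $d_h$ amounts to replacing $h(Z)$ by $h(-Z)$. So the symmetric part of $d$ comes from the even part of $h$. This proves the last sentence of (a).

**Continuity of $\varphi$.** Let $q$ be the odd part of $h$. It vanishes on the cone over $U$ and on its negative, so
$$\tfrac12\big(d(x,y)-d(y,x)\big)=\int_0^\infty q(Y-\lambda X)\frac{d\lambda}\lambda+\varphi(y)-\varphi(x).$$
Integrate in $x$ against some $\chi\in C_c^\infty(U)$ with $\int\chi=1$. For $y$ in a compact subset of $U$, only $\lambda$ in a compact subset of $(0,\infty)$ contributes. In the variable $\lambda X$, the term containing $q$ is then a convolution of $q$ with a test function, evaluated at $Y$. It is smooth in $y$, so $\varphi$ has a continuous representative.

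**The sign condition and the converse.** Now let $d$ be any continuous function satisfying (4). We show that $d$ is additive on segments in $U$, and that it satisfies the triangle inequality on $U$ if and only if $G_h\ge0$. This completes (a).

The integral (1) is unchanged when $X$ or $Y$ is multiplied by a positive number. Hence, on any $U'\Subset U$ and for $\gamma$ near $I$,
$$d_{h\circ\gamma}(x,y)=d_h(\gamma x,\gamma y).$$
The averages $h_\rho=\int(h\circ\gamma)\rho\,d\gamma$ and $\varphi_\rho=\int(\varphi\circ\gamma)\rho\,d\gamma$ are smooth, because the actions are transitive. The function $h_\rho$ is even over $U'$, and $d_\rho=d_{h_\rho}+[\varphi_\rho]$ there. By Lemma 4, $d_\rho$ is additive on segments, and so is its limit $d$. By Lemmas 1 and 4, $d_\rho$ satisfies the triangle inequality on $U'$ exactly when $G_{h_\rho}\ge0$ over $U'$.

If $d$ satisfies the triangle inequality, so does every $d_\rho$. Since $h_\rho\to h$ in $L^2$, Lemma 5 gives $G_h\ge0$.

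Conversely, let $J$ be the Jacobian matrix of $x\mapsto\gamma x$. For smooth $h$, differentiating the equivariance identity gives
$$G_{h\circ\gamma}(x,v)=J^TG_h(\gamma x,Jv)J.$$
By the same approximation, this holds for $h\in\mathcal H_U$. So $G_h\ge0$ implies $G_{h_\rho}\ge0$. Every $d_\rho$ then satisfies the triangle inequality, and so does $d$. ∎

**Proof of the Corollary.** The Lagrangian $|v|$ satisfies Hamel's equations and has Hessian $I-vv^T$ when $|v|=1$. So $F_h+\nabla\varphi\cdot v+c|v|$ is a Finsler metric for $c>c_0$, and it is projective by Lemma 1. For a projective Finsler metric on $\Omega$, apply Theorem 1(b) on a slightly larger domain; then $c_0<0$ and we take $c=0$. For a general projective metric, apply it to $d_\rho$. Then $c_0\le0$, and we let $c\downarrow0$ and $\rho\to I$. ∎

## 5. Proof of Theorem 2

Pairing (5), (6) or the balance integral with a test function amounts to pairing $a$ and $b$ with compactly supported functions on $\Pi$. These functions are smooth. To see this, move $(\xi,p)$ to a fixed hyperplane by a rigid motion depending smoothly, locally, on $(\xi,p)$; this transfers the dependence on $(\xi,p)$ to the test function. All three expressions therefore extend continuously to distributions. They are also equivariant under rigid motions.

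**Part (b).** The formula
$$m(-p,\xi)=(2\pi)^n\Big(-\frac{a(\xi,p)}\pi+\frac i2\,b(\xi,p)\Big),\qquad|\xi|=1,\tag{13}$$
identifies smooth even–odd pairs $(a,b)$ with smooth functions $m$ on $\Gamma(\Omega)$ that are homogeneous of degree $-n-1$ and satisfy $m(-\zeta)=\overline{m(\zeta)}$. Use polar coordinates and
$$\int_0^\infty e^{irt}dr=\pi\delta(t)+i\,\mathrm{p.v.}\frac1t.$$
The terms odd in $\xi$ cancel, and the inverse Fourier transform of (7) is exactly $Q_{a,b}$. In particular, $Q_{a,b}$ determines $(a,b)$.

By Lemma 3(a), every Hamel Lagrangian $F$ therefore satisfies $D_v^2F=Q_{a,b}$ for a unique smooth pair. Since
$$0=Q_{a,b}(x,v)v=\tfrac12\int\xi\,b(\xi,\xi\cdot x)\,d\xi,$$
the function $b$ is balanced.

Conversely, for smooth $(a,b)$ with $b$ balanced, define
$$F_{a,b}(x,v)=\tfrac12\int_{S^{n-1}}\Big[|\xi\cdot v|\,a(\xi,\xi\cdot x)+(\xi\cdot v)\log|\xi\cdot v|\;b(\xi,\xi\cdot x)\Big]d\xi.$$
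Rotating $v$ to a fixed direction shows that this is smooth for $v\ne0$. It is homogeneous of degree one because $b$ is balanced. For fixed $\xi$, the integrand depends only on $\xi\cdot x$ and $\xi\cdot v$, so Hamel's equations hold. Its Hessian is $Q_{a,b}$, and its integral along a segment is (5).

Two Hamel Lagrangians with the same Hessian differ by an exact form, as in Step 3 of Proposition 6. This proves (b).

**Part (a), existence.** Exhaust $\Omega$ by sets $W_k\Subset\Omega$. By Lemma 2 and part (b), there are projective metrics
$$d_k=d_{a_k,b_k}+[\varphi_k]\quad\text{on }W_k,\qquad|d_k-d|\le1/k,$$
with smooth data, $b_k$ balanced and $Q_{a_k,b_k}\ge0$.

Let $m_k$ be given by (13). Any $\theta\in C_c^\infty(\Gamma(\Omega))$ is supported in some $\Gamma(W_j)$. Evaluating the first bound in (8) at $Z=0$ shows that $\int\theta m_k$ is bounded in $k$. Hence $a_k$ and $b_k$ are bounded on each test function. By the Banach–Steinhaus theorem and a diagonal argument, a subsequence converges to some $(a,b)$ in $\mathcal D'(\Pi)$. Parity, balance and positivity pass to the limit.

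Along this subsequence $[\varphi_k]$ converges in distributions. Fix $\chi\in C_c^\infty(W_1)$ with $\int\chi=1$, and normalize $\int\chi\varphi_k=0$. Then $\varphi_k(y)=\int\chi(x)[\varphi_k](x,y)\,dx$ converges to a distribution $\varphi$, and $d=d_{a,b}+[\varphi]$.

**Part (a), converse and uniqueness.** Average a representation of $d$ over rigid motions near the identity, using a smooth probability density. Rigid motions act transitively on points and on cooriented hyperplanes. So on any $W\Subset\Omega$ the averaged data are smooth, and they retain parity, balance and positivity. By (b) and Lemma 1, the average of $d$ is a projective metric. These averages converge locally uniformly to $d$, so $d$ is a projective metric.

If $d_{a,b}+[\varphi]=0$, the same averaging and part (b) show that all averages of $a$ and $b$ vanish. Hence $a=b=0$.

**Part (c).** The listed functions are odd. They are balanced because $\mathcal Y_k$ is orthogonal to polynomials of degree $j+1<k$. Both properties pass to limits.

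For the converse we use Helgason's range and support theorems [He, Ch. I, §2]:

> Suppose $u\in C_c^\infty(S^{n-1}\times\mathbb R)$ is even, and each moment $\int u(\xi,p)p^l\,dp$ is the restriction of a homogeneous polynomial of degree $l$. Then $u$ is the Radon transform of some $f\in C_c^\infty(\mathbb R^n)$. If $u$ vanishes on all hyperplanes missing a compact convex set $K$, then $\operatorname{supp}f\subset K$.

Let $b$ be smooth, odd and balanced. Fix $x_0\in\Omega$ and put $A(\xi,p)=\int_{\xi\cdot x_0}^pb(\xi,t)\,dt$. Then $A$ is even, and
$$\int A(\xi,\xi\cdot x)\,d\xi=0\qquad(x\in\Omega),\tag{14}$$
because this function has zero gradient and vanishes at $x_0$.

We claim that $A$ lies in the $C^\infty(\Pi)$-closed span of the functions $\mathcal Y_kp^l$ with $k-l\in\{2,4,\dots\}$. Let $u$ be an even, compactly supported distribution on $\Pi$ that annihilates them. By parity, it annihilates $\mathcal Y_kp^l$ whenever $k>l$.

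Smooth $u$ by averaging over small rotations of $\xi$ and convolving in $p$ with an even mollifier. The result $u_\varepsilon\in C_c^\infty(\Pi)$ is even and annihilates the same functions. Its $l$-th moment therefore contains only harmonics of degrees $l,l-2,\dots$, so it is a homogeneous polynomial of degree $l$. All hyperplanes in its support meet one compact convex subset of $\Omega$. Hence $u_\varepsilon$ is the Radon transform of some $f\in C_c^\infty(\Omega)$, and (14) gives
$$\langle u_\varepsilon,A\rangle=\int f(x)\int A(\xi,\xi\cdot x)\,d\xi\,dx=0.$$
Thus $\langle u,A\rangle=0$, and the Hahn–Banach theorem proves the claim. Differentiating in $p$ proves (c) for smooth $b$.

For a distribution $b$, average over small rigid motions, apply the smooth case on each $W_k$, and take a diagonal sequence. ∎

## 6. Proof of Theorem 3

We construct the metric from a solution of the curved analogue of (14). The solution is far from unique, and we use that freedom to make the metric nondegenerate.

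Work near $0\in\mathbb R^2$. Let $e_\theta=(\cos\theta,\sin\theta)$ and $\nu_\theta=(-\sin\theta,\cos\theta)$. Let $c_{\theta,p}(t)$ be the path with initial point $p\nu_\theta$ and initial velocity $e_\theta$. By the inverse function theorem, $(t,p)\mapsto c_{\theta,p}(t)$ is a diffeomorphism near the origin, uniformly in $\theta$.

Its inverse gives a smooth function $p=P(x,\theta)$ on $W\times S^1$, where $W$ is a small disc, with
$$P(x,\theta)=\nu_\theta\cdot x+O(|x|^2).$$
The level curves of $P(\cdot,\theta)$ are paths. Denote their oriented unit tangent by $E(x,\theta)$, so that $E(0,\theta)=e_\theta$. For $M\in C^\infty(S^1\times\mathbb R)$, put
$$R^*M(x)=\int_0^{2\pi}M(\theta,P(x,\theta))\,d\theta.$$

**Lemma 8.** *There is a smooth real $M$ with $R^*M=0$ near $0$ and $\partial_pM(\theta,0)>0$ for all $\theta$.*

*Proof.* **Step 1: a local right inverse.** Shrink $W$ so that $|\nabla_xP|\ge1/2$. For $g\in C_c^\infty(W)$ define
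$$Kg(\theta,p)=(2\pi)^{-2}\int_0^\infty\!\!\int e^{ir(p-P(y,\theta))}g(y)\,dy\;r\,dr.$$
Integration by parts in $y$ shows that $K:C_c^\infty(W)\to C^\infty(S^1\times\mathbb R)$ is continuous. Put $\phi(x,r\nu_\theta)=rP(x,\theta)$. Then
$$R^*Kg(x)=(2\pi)^{-2}\iint e^{i(\phi(x,\xi)-\phi(y,\xi))}g(y)\,dy\,d\xi.$$

The phase equals $(x-y)\cdot\Xi$, where $\Xi=\int_0^1\nabla_x\phi(y+t(x-y),\xi)\,dt$. At $x=y=0$ we have $\Xi=\xi$. Shrink $W$ so that $\|\partial_\xi\Xi-I\|\le1/2$. Then $\xi\mapsto\Xi$ is a homogeneous diffeomorphism of $\mathbb R^2\setminus\{0\}$.

Bounded frequencies contribute a smooth kernel. On the remaining frequencies, take $\Xi$ as the new variable (Kuranishi's substitution). The amplitude is then positive and homogeneous of degree zero for large $|\Xi|$. Thus $R^*K$ is an elliptic pseudodifferential operator of order zero. It has a properly supported parametrix $\Lambda$, with $R^*K\Lambda=I-S$ and $S$ an operator with smooth kernel.

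Choose $\chi\in C_c^\infty(W)$ with $0\le\chi\le1$ and $\chi=1$ on a disc $W_0$ about $0$. Take its support so small that $\chi S$ has norm at most $1/2$, in the supremum norm, on functions supported in $\operatorname{supp}\chi$.

For real $\psi\in C_c^\infty(W_0)$, solve $g=\psi+\chi Sg$ by a Neumann series. The solution is smooth and supported in $\operatorname{supp}\chi$, and $\|g\|_{C^k}\le C_k\|\psi\|_{C^k}$ for every $k$. Put $L\psi=\operatorname{Re}K\Lambda g$. For some $N$ and $C$ independent of $\psi$, we obtain
$$R^*L\psi=\psi\ \text{ on }W_0,\qquad\sup_\theta|\partial_pL\psi(\theta,0)|\le C\|\psi\|_{C^N}.\tag{15}$$

**Step 2: an approximate solution.** Since $\int\nu_\theta\,d\theta=0$, we have $R^*p=O(|x|^2)$. Also,
$$R^*\big(a(\theta)p^k\big)=\int a(\theta)(\nu_\theta\cdot x)^k\,d\theta+O(|x|^{k+1}).$$
The powers $(\nu_\theta\cdot x)^k$ span the homogeneous polynomials of degree $k$. So the integral equals any prescribed such polynomial for a suitable smooth $a$. Inductively choose
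$$M_0=p+\sum_{k=2}^Na_k(\theta)p^k\quad\text{with}\quad R^*M_0=O(|x|^{N+1}).$$

**Step 3: correction.** Let $\eta$ be a smooth cutoff equal to $1$ near $0$, and put $\psi_\varepsilon(x)=\eta(x/\varepsilon)R^*M_0(x)$. Then $\|\psi_\varepsilon\|_{C^N}=O(\varepsilon)$. By (15), $M=M_0-L\psi_\varepsilon$ satisfies $R^*M=0$ near $0$ and $\partial_pM(\theta,0)=1+O(\varepsilon)$. Take $\varepsilon$ small. ∎

With this $M$, and a vector $q\in\mathbb R^2$ to be chosen, set
$$\Phi(x,\theta)=\int_0^\theta M(t,P(x,t))\,dt-q\cdot x.$$
For $x$ near $0$ this is $2\pi$-periodic in $\theta$, because $R^*M=0$. So $\theta\mapsto\nabla_x\Phi(x,\theta)$ is a closed curve, with velocity $\partial_pM(\theta,P)\,\nabla_xP$.

At $x=0$ the velocity is a positive multiple of $\nu_\theta$. The curve is therefore a simple convex curve of positive curvature, with outward normal $e_\theta$. Choose $q$ so that it surrounds the origin. For $x$ near $0$, the curve remains convex, positively curved and surrounds the origin. Its outward unit normal is perpendicular to $\nabla_xP$, so by continuity it equals $E(x,\theta)$.

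The support function
$$F(x,v)=\max_\theta\ \nabla_x\Phi(x,\theta)\cdot v$$
is thus a Finsler metric. For each $\theta$ we have $\nabla_x\Phi(x,\theta)\cdot v\le F(x,v)$, with equality for $v=E(x,\theta)$. Hence the oriented level curves of $P(\cdot,\theta)$ minimize $F$-length, and so are geodesics.

Finally, $\theta\mapsto E(x,\theta)$ is the Gauss map of a closed convex curve, so it takes every direction. Through each point and in each direction there is therefore a curve that is both a path and a geodesic. Uniqueness for the two differential equations shows that the families coincide. ∎
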